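\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[]{Geodesic open books, dimers \\ and Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\OO$ be a closed oriented hyperbolic surface or $2$-orbifold. We prove that every open book on the unit cotangent bundle of $\OO$ whose pages are positive Birkhoff sections of the geodesic flow is the boundary of a Lefschetz fibration on the disk cotangent bundle, resolved over the cone points. In particular its monodromy is a product of right-handed Dehn twists. Earlier constructions, based on divides, require a binding that is invariant under reversing the geodesics. We replace divides by dimer models, and show that every null-homologous link of closed geodesics is carried by a consistent one. As an application, every finite union of periodic orbits over the $(2,3,7)$ triangle orbifold is a fibered link with positive monodromy.
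\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Let $G$ be a cocompact discrete group of orientation-preserving isometries of the hyperbolic plane $\HH$. The quotient $\OO=G\backslash\HH$ is a closed oriented hyperbolic surface, possibly with cone points. Its unit tangent bundle $Y$ is a closed $3$-manifold. We identify $Y$ with the unit cotangent bundle and orient it by $\alpha\wedge d\alpha$, where $\alpha$ is the Liouville form. The Reeb flow of $\alpha$ is the geodesic flow.

The manifold $Y$ bounds the disk cotangent bundle $DT^*\OO$, which has a singularity of type $A_{n-1}$ over each cone point of order $n$. Let $W$ be the smooth $4$-manifold obtained by replacing a neighborhood of each singularity with the corresponding plumbing of $(-2)$-spheres. For a surface, $W=DT^*\OO$.

We call an open book on $Y$ \emph{geodesic} if its pages are positive Birkhoff sections. This means that the binding is a union of periodic orbits, that the flow orients the binding as the boundary of a page, that the flow is positively transverse to the interiors of the pages, and that every orbit meets each page within a bounded time. A Lefschetz fibration is \emph{allowable} if its vanishing cycles are homologically non-trivial in the fiber.

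\begin{theorem}\label{thm: main}
Every geodesic open book on $Y$ is the boundary of an allowable Lefschetz fibration $W\to D^2$. In particular, if $S$ is its page, then its monodromy is a product of $\chi(W)-\chi(S)$ right-handed Dehn twists.
\end{theorem}

This does not follow from the Stein fillability of $(Y,\ker\alpha)$, since a Stein fillable contact structure may be supported by an open book whose monodromy has no positive factorization \cite{bev, wa}.

Dehornoy and Ozbagci \cite{do} proved that three constructions of open books from an admissible divide on a surface agree: a complex one, a contact one and a dynamical one. Consequently the classical Birkhoff sections are pages of Lefschetz fibrations on the disk cotangent bundle. At the end of their paper they ask about the Lefschetz fibrations that fill the other Birkhoff sections bounded by the link of a divide. Theorem~\ref{thm: main} provides a fibration on the disk cotangent bundle for all of these. It also applies to arbitrary bindings, for which no divide is available, and to orbifolds.

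The object that replaces the divide is the following. Let $L\subset Y$ be a finite union of periodic orbits, which we call a \emph{geodesic link}. It lifts to a locally finite family of oriented geodesics in $\HH$.

\begin{definition}\label{def: diagram}
A \emph{diagram} for $L$ is a $G$-invariant family $D$ of oriented embedded lines in $\HH$, called \emph{strands}, in equivariant bijection with these geodesics. We require that the strands be in general position and avoid the fixed points of elliptic elements. The diagram is \emph{reduced} if no two strands pass through two common points in the same order. The positive unit tangent vectors of the strands project to a link $L(D)\subset Y$.
\end{definition}

A \emph{region} is a component of the complement of the strands. The regular fiber of $Y\to\OO$ is torsion in $H_1(Y)$. Hence, if $L(D)$ is null-homologous, each region has an \emph{index}, namely the linking number of $L(D)$ with the counterclockwise fiber over one of its points. We say that $D$ is \emph{alternating} if every index is $-1$, $0$ or $1$. The corresponding regions, and their images in $\OO$, are called \emph{black regions}, \emph{faces} and \emph{white regions}. Each crossing then joins a black region to a white one. The resulting bipartite graph is a consistent dimer model, and the strands are its zigzag paths.

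\begin{theorem}\label{thm: dimer}
Every null-homologous geodesic link $L$ has a reduced alternating diagram $D$, and $L(D)$ is isotopic to $L$.
\end{theorem}

Suppose that the regions of $D$ are disks. The \emph{conjugate surface} $S_D$ is made of one disk for each black or white region in $\OO$ and one half-twisted band for each crossing. The boundary of a face $F\subset\OO$ determines a simple closed curve $c_F$ on $S_D$. Let $n_F$ be the order of the cone point in $F$, with $n_F=1$ if there is none.

\begin{theorem}\label{thm: factor}
Let $L$ be the binding of a geodesic open book, and let $D$ be a reduced alternating diagram for $L$. Then the regions of $D$ are disks, the page is $S_D$, and the monodromy is the product, in a suitable order, of the powers $\tau_{c_F}^{\,n_F}$ of the right-handed Dehn twists along the curves $c_F$.
\end{theorem}

Thus the geodesic open books with a given binding all have the same page and the same vanishing cycles, and only the order of the twists changes. For links of divides a statement of this kind is due to Marty \cite{mar}.

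Geodesic open books are most abundant over spheres with three cone points. By work of Dehornoy \cite{de} and Ghys \cite{gh09}, every null-homologous geodesic link over such an orbifold is the binding of one.

\begin{corollary}\label{cor: triangle}
Let $\OO$ be a hyperbolic sphere with three cone points of orders $p,q,r$. Every null-homologous geodesic link in $Y$ is fibered, and if $S$ is its fiber, then its monodromy is a product of $p+q+r-1-\chi(S)$ right-handed Dehn twists. For $(p,q,r)=(2,3,7)$ this holds for every geodesic link.
\end{corollary}

\begin{remark}
We only consider embedded Birkhoff sections with positive boundary. The fibration in Theorem~\ref{thm: main} is smooth, and we do not compare the Stein structure that it defines with the canonical one.
\end{remark}

\subsection{Earlier constructions}
Birkhoff \cite{bi} and Fried \cite{fr} built sections bounded by the two lifts of each curve in a filling system of geodesics. Cossarini and Dehornoy \cite{cd} classified the sections with such a symmetric boundary, and Marty \cite{mar} wrote their monodromies as products of Dehn twists. On the complex side, A'Campo \cite{ac} and Ishikawa \cite{is} obtained positive factorizations from divides, and Ozbagci \cite{oz} constructed genus one Lefschetz fibrations on disk cotangent bundles. To our knowledge, the only large class of non-symmetric geodesic links known to have positive monodromy comes from the non-compact modular orbifold. There Ghys \cite{gh07} identified the geodesic links with Lorenz links, which are closures of positive braids by Birman and Williams \cite{bw}.

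Several of our tools come from the theory of dimers. Alternating diagrams in a disk are due to D.~Thurston \cite{dt} and Postnikov \cite{po}, and Lemma~\ref{lem: disk} is an equivariant form of their existence theorem. On the torus, the analogue of Theorem~\ref{thm: dimer} is due to Gulotta \cite{gu} and to Goncharov and Kenyon \cite{gk}. The latter authors also cut the surface into disks, and they use the conjugate surface. Consistency in higher genus was studied by Bocklandt \cite{bo}, and the angles in Lemma~\ref{lem: angles} are modeled on the zigzag fans of \cite{br, gu}. Futaki and Ueda \cite{fu} associated Lefschetz fibrations with dimer models on the torus, and conjugate surfaces appear as Lagrangian fillings in \cite{stwz}. We use curve shortening to control links of tangent vectors as Angenent does in \cite{an05}.

\medskip
\noindent{\bf Outline of the paper:} In Section~\ref{sec: links} we compare the link of a reduced diagram with the geodesic link. We prove Theorem~\ref{thm: dimer} in Section~\ref{sec: alt}. In Section~\ref{sec: weights} we turn a Birkhoff section into positive weights on the crossings, and in Section~\ref{sec: lef} we turn such weights into a Lefschetz fibration. The remaining proofs are completed in Section~\ref{sec: proof}.

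\section{Diagrams and their links}\label{sec: links}

We write $\widehat c$ for the lift to $Y$ of an oriented regular curve $c$ by its positive unit tangent vectors. A tangency between two oriented curves is \emph{direct} if their orientations agree there. Thus two lifts meet exactly at the direct tangencies.

A class $\theta\in H^1(Y\setminus L(D);\Z)$ is \emph{normalized} if it takes the value $1$ on every positive meridian. Such a class exists exactly when $L(D)$ is null-homologous. Its value on the fiber over a point $x\in\HH$ is the index $k(x)$.

\begin{lemma}\label{lem: local}
Let $\theta$ be a normalized class.

{\em (1)} The index drops by one when a strand is crossed from its right to its left.

{\em (2)} The index at a fixed point of order $n$ is divisible by $n$.

{\em (3)} The index $k(x)$ depends only on the homology class of $L(D)$ in the complement of the fiber over $x$.

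{\em (4)} Suppose that part of a closed curve $c$ is a graph over an arc of a strand, with the same direction. If the graph is modified on a compact subinterval, then $\theta(\widehat c)$ changes by half the change in its number of crossings with that arc.
\end{lemma}

\begin{proof}
Take coordinates in which the strand is the $x$-axis, and let $\varphi$ be the angle of a vector with $\partial_x$. Along the lifted strand, $\alpha\wedge d\alpha$ is a positive multiple of $dx\wedge d\varphi\wedge dy$. So $\theta$ is represented locally by $\frac1{2\pi}\,d\arg(\varphi+iy)$.

A fiber makes half a negative turn around the lifted strand when $y>0$, and half a positive turn when $y<0$. This gives (1). Along the lift of a graph $y=h(x)$, the angle $\varphi$ has the sign of $h'$. Hence $\varphi+iy$ crosses the real axis in the positive sense at each zero of $h$, which gives (4).

The fiber over a fixed point of order $n$ covers an exceptional fiber of $Y$ exactly $n$ times, which gives (2). Finally, (3) is a general property of linking numbers.
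\end{proof}

The class of a geodesic open book with binding $L$ is the class $\theta\in H^1(Y\setminus L;\Z)$ of its fibration. It is normalized, and it has two further properties.

(P1) It is positive on every periodic orbit outside $L$.

(P2) It is positive on the \emph{parallel} of every component $\gamma$ of $L$, that is, on the lift of a nearby equidistant curve.

The first is clear. For the second, the parallel is homotopic in $Y\setminus L$ to the core of one half of the local stable manifold of $\gamma$. An orbit in this half-annulus winds around it forever. It also crosses a page positively at bounded time intervals, so $\theta$ is positive on the core.

\begin{proposition}\label{prop: flow}
Let $D$ be a reduced diagram for $L$.

{\em (1)} The link $L(D)$ is isotopic to $L$.

{\em (2)} Let $\theta$ be the class of a geodesic open book with binding $L$, transported to $Y\setminus L(D)$ by the isotopy constructed in {\em (1)}. Let $g\in G$ be hyperbolic, and let $c$ be an oriented essential embedded closed curve in the annulus $\langle g\rangle\backslash\HH$ with no direct tangency with a strand. Then $\theta(\widehat c)>0$.
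\end{proposition}

\begin{proof}
We use two facts about the curve shortening flow. By Grayson's theorem \cite{gr}, an essential embedded closed curve in a hyperbolic annulus flows for all time, stays embedded, and converges smoothly to the closed geodesic. By Angenent's Sturm theorem \cite{an88}, the tangencies between two distinct solutions are isolated in space and time. Near each tangency the curves have at least two crossings just before it, and at most one just after. Elsewhere their crossings move continuously.

(1) Let all strands flow. The quotient of a strand by its stabilizer is an essential embedded curve in an annulus, so the strands stay embedded and converge to their geodesics. Crossings are never created, and those that survive keep their order along each strand. Hence at no time do two strands have two crossings in the same order. Just before a direct tangency they would have two such crossings, so no direct tangency occurs. The lifts therefore form an isotopy of links $L_t$, which converges smoothly to $L$.

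(2) Let $c$ flow together with the strands, and transport $\theta$ to the complement of $L_t$. The number $\theta(\widehat c_t)$ can change only at a direct tangency of $c_t$ with a strand. By Lemma~\ref{lem: local}(4) it then decreases. So it suffices to show that it is positive for large $t$.

The curve $\widehat c_t$ converges to a positive multiple of a periodic orbit $\gamma$. If $\gamma\not\subset L$, we conclude by (P1). Otherwise, for large $t$ the curve $c_t$ is a graph over the corresponding strand. The local formula in the proof of Lemma~\ref{lem: local} shows that $\theta(\widehat c_t)$ is a positive multiple of the value of $\theta$ on the parallel of $\gamma$, plus half the number of zeros of this graph. We conclude by (P2).
\end{proof}

\begin{corollary}\label{cor: disks}
If $L$ is the binding of a geodesic open book, then the regions of any reduced diagram for $L$ are bounded disks.
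\end{corollary}

\begin{proof}
By cocompactness, an unbounded region has an infinite stabilizer, which contains a hyperbolic element $g$. Then $\langle g\rangle\backslash\HH$ contains an essential embedded curve $c$ disjoint from the strands. Rotating the tangent vectors of $c$ by $\pi$ shows that $\theta$ takes opposite values on the lifts of $c$ and of its reverse. This contradicts Proposition~\ref{prop: flow}(2). Bounded regions are simply connected because every strand is unbounded.
\end{proof}

\section{Alternating diagrams}\label{sec: alt}

In this section we prove Theorem~\ref{thm: dimer}. We cut $\HH$ into convex tiles, make the strands alternate along the edges, and redraw them inside each tile.

\subsection{Diagrams in a disk}
An oriented arc $a$ properly embedded in a disk has an \emph{entry} $a_-$ and an \emph{exit} $a_+$. Two such arcs $a,b$ are \emph{aligned} if their endpoints occur in the cyclic order $a_-,a_+,b_+,b_-$, read in one direction or the other. As before, a system of arcs is \emph{reduced} if no two arcs pass through two common points in the same order.

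\begin{lemma}\label{lem: aligned}
{\em (1)} Exchanging the entry of one arc with an adjacent exit of another does not affect whether the two are aligned.

{\em (2)} In a reduced system, aligned arcs are disjoint.
\end{lemma}

\begin{proof}
(1) In the aligned order, $a_-$ and $b_+$ are not adjacent among the four endpoints. So the arcs are aligned neither before nor after such an exchange.

(2) If aligned arcs $a,b$ meet, they meet at least twice. Let $x$ and $x'$ be the first and the last common point along $a$. Since the system is reduced, they are the last and the first common point along $b$. Follow $a$ from $a_-$ to $x$ and then $b$ to $b_+$. Follow $b$ from $b_-$ to $x'$ and then $a$ to $a_+$. These two paths are disjoint, but their endpoints interlace. This is impossible.
\end{proof}

Consider a disk with $2N$ marked points on its boundary, alternately entries and exits, and a pairing of the entries with the exits. Label the boundary intervals by $0$ and $-1$, so that the label drops by one from the right of an arc to its left. For any system of arcs realizing the pairing, the same rule extends the labels to the complement of the arcs.

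Suppose that $\Z/n$ acts by rotations preserving these data. For an invariant system avoiding the center, the label of the center modulo $n$ depends only on the data. Indeed, moving an orbit of arcs across the center changes it by $\pm n$.

\begin{lemma}\label{lem: disk}
If the label of the center is divisible by $n$, then the pairing is realized by an invariant reduced system of embedded arcs that avoids the center, is in general position, and has all its labels in $\{-1,0,1\}$.
\end{lemma}

\begin{proof}
We use induction on $N$ and, for fixed $N$, descending induction on the number of aligned pairs. The case $N=0$ is trivial.

If the two endpoints of some arc are adjacent, draw this arc and its translates as small caps along the boundary. Then apply the induction to a smaller disk that misses the caps.

From now on assume that no arc has adjacent endpoints. We claim that $N\geq 2n$. Otherwise $N=n$, and the arcs are the translates of a single arc. Draw it with the center on its right and $2j$ marked points on its left, where $0\le j<n$. Each boundary interval labeled $0$ lies on the left of exactly $j$ arcs, so the center has label $j$. Hence $j=0$, and the endpoints are adjacent after all.

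Choose an arc $a$, and a side of it, containing as few marked points as possible. On that side, the two marked points following $a_-$ are an exit $m_+$ and an entry $b_-$. The arcs $a,m,b$ are distinct, since no arc has adjacent endpoints. By minimality, $b_+$ is on the other side of $a$. Therefore exchanging the entries $a_-$ and $b_-$ turns the interlaced pair $a,b$ into an aligned pair. By Lemma~\ref{lem: aligned}(1), the exchange does not affect the alignment of any other pair.

Perform this exchange together with its translates. They involve disjoint pairs of entries because $N\ge 2n$, so the number of aligned pairs increases. The original pairing is recovered from the new one by adding, in a collar, one triple point of $a,m,b$ for each exchange. The six sectors at a triple point are labeled alternately $0$ and $-1$. In particular the new pairing satisfies the hypothesis on the center, and we realize it in a smaller disk by induction. Add the collar, and perturb each triple point so that the resulting small triangle has label $1$.

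It remains to check that the new system is reduced. By Lemma~\ref{lem: aligned}(2), the arcs $a$ and $b$ are disjoint in the smaller disk. They do not meet at another triple point, since each triple point involves only one exiting arc. So they cross only once. The new crossing of $a$ and $m$ is the first of their crossings along $a$ and the last along $m$, so it creates no pair of crossings in the same order. The same holds for $b$ and $m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: dimer}}
The isotopy is given by Proposition~\ref{prop: flow}(1), so we only have to construct $D$. We proceed in four steps.

\smallskip
\emph{Step 1: a point of index zero.} Let $k$ be the index function of the geodesics themselves, and let $S$ be a $2$-chain bounded by $L$. The Levi-Civita connection form $\omega$ on $Y$ vanishes on $L$, and $d\omega$ is the pullback of the area form, up to sign. The degree of the projection $S\to\OO$ at $x$ is $k(x)$, up to a global sign. Hence
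\[
\int_\OO k\,dA=\pm\int_S d\omega=\pm\int_L\omega=0 .
\]
The integer-valued function $k$ jumps by at most one along a generic path. It therefore vanishes on a non-empty open set. Choose $x_0$ in this set, off the geodesics and with trivial stabilizer.

\smallskip
\emph{Step 2: tiles.} The Delaunay tiling of the orbit $Gx_0$ is $G$-invariant. Its tiles are compact convex polygons with vertices in $Gx_0$. Replace each oriented geodesic by the equidistant curve at distance $\varepsilon$ on its left. For small $\varepsilon$, and after moving $x_0$ slightly, these curves have the following properties:

$\bullet$ they avoid the vertices and the elliptic fixed points;

$\bullet$ they cross the edges transversely, at distinct points;

$\bullet$ each crosses the same edges and tiles as its geodesic, once each and in the same order;

$\bullet$ any two of them meet at most once.

\noindent The index is still zero at the vertices. We claim:

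\smallskip
\noindent $(*)$ \emph{If two of the curves both cross a tile $\Delta$ and later a tile $\Delta'$, then they are aligned in $\Delta$ or in $\Delta'$.}
\smallskip

Indeed, take a geodesic $\mu$ separating the interiors of $\Delta$ and $\Delta'$. Each of the two curves has its ideal endpoints on opposite sides of $\mu$. Being a circular arc, it crosses $\mu$ exactly once, and both curves cross in the same direction. In at least one of the two open half-planes they are disjoint. There they are two rays, both directed toward $\mu$ or both directed away from it. So they are aligned in the tile lying on that side.

\smallskip
\emph{Step 3: edges.} Since the index vanishes at both ends of an edge, equally many curves cross it in each direction. Slide the crossing points along the edge so that the labels along it read $0,-1,0,\dots,-1,0$, keeping the order among the points of each direction. This can be done equivariantly. If an element of order two reverses an edge, the even number of points can be placed symmetrically, off the midpoint.

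In each tile we have only exchanged entries with adjacent exits of other curves. So $(*)$ still holds, by Lemma~\ref{lem: aligned}(1). Entries and exits now alternate around each tile.

\smallskip
\emph{Step 4: redrawing.} The stabilizer of a tile is a cyclic group of rotations, say of order $n$. The label of its center was not changed in Step 3, so it is divisible by $n$ by Lemma~\ref{lem: local}(2). Apply Lemma~\ref{lem: disk} to one tile in each $G$-orbit and translate the result. The arcs fit together into a diagram $D$ for $L$.

The diagram $D$ is reduced. Suppose that two strands had two crossings in the same order. These could not lie in one tile, so they would lie in two tiles that both strands visit in the same order. This contradicts $(*)$ and Lemma~\ref{lem: aligned}(2).

Finally, each strand crosses the same edges as its geodesic and is embedded in each tile. Hence the two are regularly homotopic, equivariantly under their stabilizer, in the complement of the vertices. By Lemma~\ref{lem: local}(3), the index of $D$ is zero at the vertices. By Lemma~\ref{lem: local}(1), it then agrees with the labels everywhere. So $D$ is alternating. \qed

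\section{Birkhoff sections and positive weights}\label{sec: weights}

Let $D$ be a reduced alternating diagram whose regions are bounded disks. By Lemma~\ref{lem: local}(1), the strands run counterclockwise around black regions and clockwise around white ones. Each of these regions has at least two corners, because strands are embedded lines. By Lemma~\ref{lem: local}(2), every elliptic fixed point lies in a face.

At a crossing, one face lies between the two outgoing rays and one lies between the two incoming rays. Draw an arrow through the crossing, from the first face to the second. The arrow thus points \emph{against} both strands. We obtain a directed graph $\widetilde Q$ in $\HH$ whose vertices are the faces, with a finite quotient $Q$ in $\OO$. The complementary cells of $\widetilde Q$ correspond to the black and white regions, and each is bounded by a directed cycle.

\begin{definition}\label{def: weighting}
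A \emph{weighting} assigns a real number $R_e$ to each arrow of $Q$ and a \emph{phase} $\phi_F\in\R/\Z$ to each face, subject to two conditions:

$\bullet$ $R_e\equiv\phi_{F'}-\phi_F \pmod 1$ for every arrow $e$ from $F$ to $F'$;

$\bullet$ the numbers $R_e$ around each black or white region add up to $1$.

\noindent The weighting is \emph{positive} if every $R_e$ is positive.
\end{definition}

Let $\theta$ be a normalized class, represented by a map $Y\setminus L(D)\to\R/\Z$. The part $Y_F$ of $Y$ over a face $F$ is a solid torus, and $\theta$ vanishes on it because $F$ has index zero. Choose a base point in each $Y_F$, and let $\phi_F$ be the value of the map there. Lift each arrow $e$ to a path between base points that passes over the crossing with its vector pointing along $e$. Let $R_e$ be the net variation of the map along this path.

These data form a weighting. Indeed, the cycle around a black region can be pushed inside that region without any direct tangency, since it runs against the strands. It becomes a small clockwise circle, on whose lift $\theta$ takes the value $-k=1$. The cycle around a white region becomes a small counterclockwise circle, with value $k=1$.

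We may add real constants $t_F$ to the phases, provided that we add $t_{F'}-t_F$ to $R_e$ for each arrow $e$ from $F$ to $F'$. We say that the weightings obtained in this way \emph{represent} $\theta$.

\begin{lemma}\label{lem: angles}
For any weighting, the sum of the $R_e$ along a non-empty closed directed path in $\widetilde Q$ is positive.
\end{lemma}

\begin{proof}
Work in the disk model of $\HH$. The two outgoing rays at a crossing $e$ do not meet again, since $D$ is reduced. Their ideal endpoints are distinct, since distinct oriented axes of $G$ never share their forward endpoint. The rays bound a wedge that contains the tail face of $e$. Let $A_e>0$ be the length of the ideal arc of this wedge, the whole circle having length $1$.

We claim that the numbers $A_e$ add up to $1$ around every black or white region $P$. Let $e_1,\dots,e_d$ be the corners of $P$, in the order given by the strands. Let $r_i$ be the outgoing ray at $e_i$ of the strand that arrives at $e_i$ along $\partial P$. The wedge at $e_i$ is bounded by $r_i$, by the side $e_ie_{i+1}$ and by $r_{i+1}$, and it misses the interior of $P$. Lift the wedges, one after the other, to the universal cover of the complement of the interior of $P$ in the closed disk. The ideal endpoint of the lifted ray advances by $A_{e_i}$ at each step, always in the same direction. After $d$ steps we reach the translate of $r_1$ by the generator of the deck group. This proves the claim.

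It follows that $R-A$ is a cocycle on the cell decomposition of $\HH$ defined by $\widetilde Q$. It is therefore a coboundary, and $R$ and $A$ have the same sum along every closed path.
\end{proof}

\begin{proposition}\label{prop: positive}
The class $\theta$ of a geodesic open book with binding $L$ is represented by a positive weighting on any reduced alternating diagram for $L$.
\end{proposition}

\begin{proof}
The regions are bounded disks by Corollary~\ref{cor: disks}. Take any weighting that represents $\theta$. We first show that $R$ has positive sum along every closed directed path in $Q$. Such a path lifts to a path in $\widetilde Q$ from some face $\widetilde F$ to a translate $g\widetilde F$.

If $g$ has finite order, then a power of the path lifts to a closed path, and Lemma~\ref{lem: angles} applies. If $g$ is hyperbolic, the path lifts to a closed path in $\langle g\rangle\backslash\widetilde Q$, which decomposes into simple directed cycles. Those that are contractible in the annulus $\langle g\rangle\backslash\HH$ have positive sum by Lemma~\ref{lem: angles}. Each of the others is traced by an essential embedded curve $c$ that meets the strands only at crossings, in the direction of the arrows. Its sum equals $\theta(\widehat c)$, which is positive by Proposition~\ref{prop: flow}(2).

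Since $Q$ has finitely many simple cycles, there is a $\delta>0$ such that $R-\delta$ has non-negative sum along every closed directed path. Let $s_F$ be the least sum of $R-\delta$ along a directed path ending at $F$. For an arrow $e$ from $F$ to $F'$ we have $s_{F'}\le s_F+R_e-\delta$. Taking $t_F=-s_F$ gives a weighting whose weights are all at least $\delta$.
\end{proof}

\section{The Lefschetz fibration of a positive weighting}\label{sec: lef}

\begin{proposition}\label{prop: lef}
Let $D$ be a reduced alternating diagram whose regions are bounded disks. Suppose that a normalized class $\theta$ is represented by a positive weighting. Then there is an allowable Lefschetz fibration $W\to D^2$ with fiber $S_D$ whose boundary open book has binding $L(D)$ and class $\theta$. Its vanishing cycles are the curves $c_F$, each repeated $n_F$ times, in the cyclic order of the phases $\phi_F$.
\end{proposition}

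\begin{proof}
Let $N\subset\OO$ be a neighborhood of the bipartite graph of $D$. Its complement has one disk in each face $F$, and we call this disk $F$ as well. Let $X_0$ be the disk bundle over $N$. We first construct an open book with trivial monodromy on $\partial X_0$, and then attach the disk bundles over the faces. The choice of metric on $N$ does not affect the topology, so we use flat local coordinates. All corners are to be smoothed.

\smallskip
\emph{Step 1: local models.} Fix $\rho>1$ close to $1$. Represent a black or white region with $d$ corners by a regular $d$-gon in $\C$, centered at $0$ and of circumradius $\rho$. Its sides are at distance $a=\rho\cos(\pi/d)<1$ from the origin and have half-length $T=\rho\sin(\pi/d)$. For $d=2$ the polygon degenerates to a segment. For a point $z$ of the polygon and a vector $u\in\C$ with $|u|\le1$, set
\begin{equation}\label{eq: vertex}
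f=u-iz\quad\text{(black)},\qquad f=-\overline{(u+iz)}\quad\text{(white)} .
\end{equation}
Rotating the coordinate multiplies $f$ by a constant of modulus one.

Represent a crossing by a band $\{|s|\le1,\ |t|\le T(s)\}$. Here $a(s)^2+T(s)^2=\rho^2$, the function $a(s)\in[0,1)$ interpolates between its values for the two adjacent polygons, and $a(s)>0$ for $|s|<1$. Glue the end $s=-1$ to a side of the black polygon, rotated to be $\{z=a+it\}$. Glue the end $s=1$ to a side of the white polygon, rotated to be $\{z=-a+it\}$. Writing $u=u_s+iu_t$, set
\begin{equation}\label{eq: band}
f=(t-su_s)+i(u_t-a(s)) .
\end{equation}
At $s=\pm1$ this agrees with \eqref{eq: vertex}. The polygons and the bands form $N$, and $\partial N$ consists of the sides $t=\pm T(s)$ of the bands.

Since $\rho>1$, the function $f$ has no zero over $\partial N$. On $\{|u|=1\}$, its zeros over a polygon are the tangent vectors of the unit circle, counterclockwise for black and clockwise for white. Over a band they form the two arcs
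\[
t=\pm s\sqrt{1-a^2},\qquad u=\pm\sqrt{1-a^2}+ia .
\]
Their projections cross once, at $s=0$, and together with the arcs of unit circles they reproduce $D$. On each of the two arcs, $u$ and the tangent vector of the strand have $s$-components of the same sign, and this sign is opposite on the other arc. So the zero set is isotopic to $L(D)$, and we identify the two.

Near the point $z=1$ of a black polygon, in the coordinates of Lemma~\ref{lem: local}, we have $f=-\varphi+iy$ to first order. The white case is similar. Hence $\psi=-\frac1{2\pi}\arg f$ has degree one on positive meridians.

\smallskip
\emph{Step 2: matching the phases.} The arrow crosses a band in the direction of decreasing $t$. Along it $\operatorname{Im}f<0$, both for $u=0$ and for $u=-i$. So $\psi$ increases along the arrow, by an amount less than one.

On the zero section, the $d$ vertices of a polygon give $d$ equally spaced values of $\psi$, in the cyclic order of the arrows. The phases of the corresponding faces are in the same cyclic order, because the weights around the polygon are positive and add up to $1$. We compose $\psi$ with an orientation-preserving diffeomorphism of $\R/\Z$ that takes the first values to the second.

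Over a band we compose $\psi$ with a family $h_s$ of orientation-preserving diffeomorphisms. We require $h_s$ to take the values of $\psi$ at $t=\pm T(s)$, $u=0$ to the phases of the two adjacent faces, and to match the choices already made at $s=\pm1$. Such a family exists, since the orientation-preserving diffeomorphisms of the circle with prescribed values at two points form a contractible space.

We obtain a map
\[
\pi_0\colon\partial X_0\setminus L(D)\to\R/\Z .
\]
It is constant, equal to $\phi_F$, on the circle $\partial F$ in the zero section. Its net variation along the lift of an arrow $e$ lies in $(0,1)$ and is congruent to $R_e$, so it equals $R_e$.

\smallskip
\emph{Step 3: the trivial open book.} For fixed $s$, the part of $X_0$ over a cross-section of a band is a convex $3$-ball. On it $f$ is an affine submersion whose zero line passes through the interior. Thus $\arg f$ fibers the boundary sphere by arcs joining the two points of $L(D)$. Likewise, the part of $X_0$ over a polygon is a convex $4$-ball on which $f$ is an affine submersion. It contributes one disk to each level set.

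So $\pi_0$ is an open book whose page has one disk for each polygon and one band for each crossing. Its boundary follows the strands, so the bands are half-twisted and the page is $S_D$. The circle $\partial F$ is the curve $c_F$ on the page of phase $\phi_F$.

The spheres over the cross-sections meet every page in arcs that cut it into disks. The monodromy preserves these arcs, so it is trivial. Both $X_0$ and $S_D\times D^2$ are $4$-dimensional $1$-handlebodies. By the theorem of Laudenbach and Po\'enaru \cite{lp}, the identification of their boundaries extends to a diffeomorphism $X_0\cong S_D\times D^2$.

\smallskip
\emph{Step 4: the handles.} The normal plane to $\partial F$ in $\partial X_0$ is the plane of the vectors $u$. The page framing is the direction in this plane along which $\arg f$ is stationary. By \eqref{eq: band}, on the side $t=\pm T$ of a band it is spanned by
\[
(u_s,u_t)=(T,\pm as).
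\]
Its $s$-component never vanishes. At a vertex $z$ of a polygon it is the direction of $iz$. This is also the direction through which the tangent of $\partial F$ turns at that vertex, by an angle less than $\pi/2$ on either side. So the page framing is nowhere perpendicular to $\partial F$, and it is homotopic to the framing given by the tangent vectors of $\partial F$.

If $F$ has no cone point, the disk bundle over $F$ is a Weinstein $2$-handle with Lagrangian core $F$. Its framing is one less than the tangent framing, hence one less than the page framing. Attaching it adds a positive Lefschetz singularity with vanishing cycle $c_F$ (see \cite[Section 8.2]{gs}).

If $F$ has a cone point of order $n$, the disk bundle over $F$ is the quotient of such a handle by $\Z/n$, acting by rotation along the vanishing cycle. Attaching it adds the singularity
\[
\{xy=w^n\}\to\C,\qquad (x,y,w)\mapsto w .
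\]
Passing to $W$ replaces this by $\{xy=w^n-\epsilon\}$, which is diffeomorphic to the $A_{n-1}$ plumbing. This gives $n$ Lefschetz singularities with vanishing cycle $c_F$.

We have constructed a Lefschetz fibration on $W$. It is allowable. Indeed $0<R_e<1$, so the two faces at a crossing have different phases and are distinct. Hence $c_F$ runs exactly once over each band that it meets.

\smallskip
\emph{Step 5: the class.} Let $\theta'$ be the class of the boundary open book. Outside the solid tori $Y_F$ it is the class of $\pi_0$. It is normalized, so $\theta'-\theta$ comes from $H^1(Y;\Z)$. This group injects into $H^1(Y;\R)$, which is pulled back from the underlying surface of $\OO$ because the fiber is torsion.

The class $\theta'$ vanishes on each $Y_F$, since $\pi_0$ is null-homotopic on $\partial F\times D^2$. By Step 2, the classes $\theta'$ and $\theta$ therefore agree on the lift of every cycle of $Q$. These cycles generate the first homology of the underlying surface, so $\theta'=\theta$.
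\end{proof}

\section{Positivity of the monodromy}\label{sec: proof}

\begin{proof}[Proof of Theorems~\ref{thm: main} and~\ref{thm: factor}]
Consider a geodesic open book with binding $L$ and class $\theta$. The link $L$ is null-homologous, so it has a reduced alternating diagram by Theorem~\ref{thm: dimer}. Let $D$ be any such diagram. Its regions are disks by Corollary~\ref{cor: disks}, and $\theta$ is represented by a positive weighting by Proposition~\ref{prop: positive}.

Proposition~\ref{prop: lef} now gives an allowable Lefschetz fibration on $W$. After the isotopy of Proposition~\ref{prop: flow}(1), its boundary open book has binding $L$ and class $\theta$. Two fibers of a link complement in the same cohomology class are isotopic \cite{wt}. Two open books with isotopic pages are isotopic \cite[Proposition 1.2]{do}. The isotopy extends to $W$ through a collar, so the given open book is the boundary of a Lefschetz fibration on $W$.

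The page and the vanishing cycles are those listed in Proposition~\ref{prop: lef}. Each critical point adds one to the Euler characteristic of $S\times D^2$, so there are $\chi(W)-\chi(S)$ of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: triangle}]
Dehornoy \cite{de} proved that the geodesic flow of a hyperbolic sphere with three cone points is left-handed for the usual orientation of the unit tangent bundle, which is opposite to ours. Together with the theorem of Ghys \cite{gh09}, this shows that every null-homologous geodesic link is the binding of a geodesic open book. We apply Theorem~\ref{thm: main}, with
\[
\chi(W)=2+(p-1)+(q-1)+(r-1).
\]
For $(2,3,7)$ the manifold $Y$ is an integral homology sphere, so every link is null-homologous.
\end{proof}

\begin{remark}
Let $P$ be a filling system of closed geodesics in general position on a surface, and let $L$ consist of both lifts of each curve. Replace each curve by two opposite parallel strands, and let them cross each other so that at every double point of $P$ one of the two strips is black and the other is white. This gives a reduced alternating diagram for $L$, with one face for each region and one for each double point of $P$. So Theorem~\ref{thm: factor} gives one twist for each region and each double point, as in the factorizations of \cite{ac, is, mar}. We have not compared our factorization with Marty's curve by curve.
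\end{remark}

Two questions remain open. Does the Hurwitz class of the factorization in Theorem~\ref{thm: factor} depend on the diagram? Is every class that is represented by a positive weighting the class of a geodesic open book? A positive answer to the second would extend the classification of \cite{cd} to all geodesic links.

\end{document}
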